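\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathrm I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sn}{\mathsf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\osf}{\omega_{\mathrm{sf}}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
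\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\title{Collapsing Ricci-flat metrics on elliptic Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ricci-flat K\"ahler metrics on an elliptic Calabi--Yau manifold of any dimension $n$ as the area of the fibers tends to zero. We determine all bubbles outside a subset of codimension two in the base, for every Kodaira type. We also determine them at every semistable or cuspidal fiber, in any codimension. Each bubble is the product of $\CC^{n-2}$ with the Taub--NUT space, the Atiyah--Hitchin manifold, its double cover, or an ALG space. When all singular fibers are semistable or cuspidal, we obtain the exact asymptotics of the maximal curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
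\tableofcontents

\section{Introduction}
\subsection{Background and main results}

An \emph{elliptic Calabi--Yau manifold} is a compact K\"ahler manifold $X$ of dimension $n\ge2$, with a nowhere vanishing holomorphic $n$-form $\Omega$ and a holomorphic map $f:X\to B$ with connected fibers onto a normal K\"ahler space of dimension $n-1$. Let $D\subset B$ consist of the singular points of $B$ and the critical values of $f$. Fix K\"ahler forms $\omega_B$ and $\omega_X$, the latter of area one on the smooth fibers. By \cite{Yau}, the class $[f^*\omega_B+t\omega_X]$ contains a unique Ricci-flat K\"ahler form $\omega_t$, with metric $g_t$.

As $t\to0$, these metrics collapse with locally bounded curvature over $B\setminus D$ to a K\"ahler metric $\omega_0$ \cite{Tos,GTZ,HT}. Their Gromov--Hausdorff limit is studied in \cite{STZ,Sz25}, and bounds for $\omega_0$ near $D$ are proved in \cite{GTZ20}. These results do not describe $g_t$ near the singular fibers.

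For K3 surfaces with $24$ nodal fibers, Gross and Wilson \cite{GW} gave such a description; see also \cite{JS}. Chen, Viaclovsky and Zhang \cite[Theorem 1.1]{CVZ} treated all Kodaira types. On any elliptic K3 surface they construct a collapsing family with ALG bubbles at the fibers of finite monodromy, Taub--NUT bubbles at the $\I_\nu$ fibers, and Taub--NUT and Eguchi--Hanson bubbles at the $\I_\nu^*$ fibers. Their gluing method, like that of Li \cite{Li} for K3 fibered threefolds, uses an explicit limit metric on a curve. For an elliptic fibration with $n\ge3$, the metric $\omega_0$ is an unknown solution of a singular Monge--Amp\`ere equation, and the branches of $D$ collide. Our purpose is to determine the bubbles in this situation, for every choice of $\omega_X$.

\begin{definition}
A \emph{bubble over} $p\in B$ is a complete non-flat $2n$-manifold which is a smooth pointed limit of $(X,\lambda_jg_{t_j},x_j)$, where $t_j\to0$, $\lambda_j\to\infty$ and $f(x_j)\to p$.
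\end{definition}

\begin{definition}
Let $p\in D$ be a smooth point of $B$. We call $p$
\begin{itemize}
\item a \emph{Kodaira point} if there are coordinates $(z,w)\in\CC\times\CC^{n-2}$ at $p$ such that $D=\{z=0\}$ and $w\circ f$ is a submersion;
\item \emph{semistable} if $f^{-1}(p)$ is a reduced cycle of rational curves with $\nu\ge1$ nodes;
\item \emph{cuspidal} if $f^{-1}(p)$ is a cuspidal cubic and $p$ is not a Kodaira point.
\end{itemize}
\end{definition}

By generic smoothness, all points of $D$ outside an analytic subset of codimension at least two in $B$ are Kodaira points. At such a point the \emph{slices} $\{w\circ f=\mathrm{const}\}$ are elliptic surfaces with trivial canonical bundle. Hence $f^{-1}(p)$ is a non-multiple fiber from Kodaira's list, and type $\I_\nu$ is semistable. At a general semistable point, any number of branches of $D$ may meet, with arbitrary tangencies.

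Let $\TN$ be the Taub--NUT space whose circle at infinity has length $2\pi$.

\begin{theorem}\label{t:main}
Let $f:X\to B$ be an elliptic Calabi--Yau manifold of dimension $n$, and let $p$ be a Kodaira, semistable or cuspidal point. Up to scaling, the bubbles over $p$ are exactly the Riemannian products $\CC^{n-2}\times Y$ with $Y$ as follows.
\begin{enumerate}
\item If $p$ is semistable, then $Y=\TN$. The metrics $\pi\nu t^{-1}|\log t|\,g_t$ converge to $\CC^{n-2}\times\TN$ at each of the $\nu$ nodes of $f^{-1}(p)$.
\item If $p$ is a Kodaira point with finite monodromy, then $Y$ is one isotrivial ALG hyperk\"ahler space, whose singular fiber has the type of $f^{-1}(p)$. The metrics $t^{-1}g_t$ converge to $\CC^{n-2}\times Y$ at $f^{-1}(p)$.
\item Suppose $p$ is a Kodaira point of type $\I_\nu^*$, $\nu\ge1$. Let $l\in\{0,1,2\}$ be the number of ends of the fiber at which the two terminal components have equal $\omega_X$-area. Along the slice through $p$, the metrics $2\pi\nu t^{-1}|\log t|\,g_t$ develop $\nu+4-l$ copies of $\TN$, $2-l$ copies of the Atiyah--Hitchin manifold, and $l$ copies of its double cover. These are the spaces $Y$.
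\item If $p$ is cuspidal, then $Y$ is $\TN$ or an ALG hyperk\"ahler metric on the elliptic surface $y^2=x^3+cx+z$. Every $c\in\CC$ occurs.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:curv}
Suppose that every point of $D$ is semistable, cuspidal, or a Kodaira point with finite monodromy. Let $\nu\ge0$ be the largest number of nodes of a semistable fiber. Then, with $|\Rm|^2=R_{ijkl}R^{ijkl}$,
\[
\lim_{t\to0}\frac{t}{|\log t|}\sup_X|\Rm_{g_t}|=8\sqrt6\,\pi\nu .
\]
\end{corollary}

For such $X$ the theorem lists every bubble. This applies, for example, to a general hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^2$, where $\nu=2$, and to every smooth Weierstrass model over a smooth base.

\begin{remark}
For $n=2$, parts (1) and (2) give the corresponding conclusions of \cite{CVZ} for every $\omega_X$. The Eguchi--Hanson bubbles of \cite{CVZ} come from classes in which the terminal components have much smaller area than the fiber. By part (3) they do not appear for fixed $\omega_X$. Theorem \ref{t:main} does not cover all fibers in codimension two; see Section \ref{s:end}.
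\end{remark}

\subsection{Outline of the proof}

We estimate the given metrics, and do not glue on $X$. The basic step, in Section \ref{s:prelim}, linearizes the equation at the level of K\"ahler potentials and rules out concentration along the singular set. This step is then iterated over scales. The scheme is adapted from the non-collapsed work of Sz\'ekelyhidi \cite{Sz20} and Chiu--Sz\'ekelyhidi \cite{CS}.

Section \ref{s:ss} treats semistable fibers. The Gram matrix of the base coordinates is subharmonic, and the mean of its determinant on a fiber is fixed by the area of that fiber. This forces an almost splitting, in the spirit of \cite{ChC}, without any knowledge of $\omega_0$.

Section \ref{s:base} treats the other points down to a scale somewhat larger than the fibers. We find a tangent cone of $\omega_0$, using second differences as in \cite{BT} and a Liouville argument like the one for conical metrics in \cite{CDS}. At a cusp the tangent cone splits although $D$ does not; compare \cite{dBS}. Section \ref{s:finite} then identifies the ALG bubbles.

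In Section \ref{s:star} we construct a model metric on an $\I_\nu^*$ surface and compare $g_t$ with it. The use of Atiyah--Hitchin cores as negative charges goes back to Sen \cite{Sen} and Foscolo \cite{Fos}. Here the gluing has to be done in the given complex structure.

\section{Analytic preliminaries}\label{s:prelim}

Put $m=n-2$, $\Lambda=|\log t|$ and $dd^c=2i\p\bar\p$. We fix $t=t_j\to0$ and $x_j\in X$ with $f(x_j)\to p$. We often drop the index $j$, and we pass to subsequences freely. Constants $c,C>0$ are independent of $j$.

\subsection{Known estimates}

Write $\omega_t=f^*\omega_B+t\omega_X+dd^c\phi_t$ with $\sup\phi_t=0$. Then $t^{-1}\omega_t^n$ is a constant multiple of $\Omega\wedge\bar\Omega$, and the constant has a nonzero limit. By \cite{EGZ,DP}, \cite{Tos} and \cite{GPSS} respectively,
\begin{equation}\label{e:global}
|\phi_t|\le C,\qquad \omega_t\ge c\,f^*\omega_B,\qquad \diam(X,g_t)\le C .
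\end{equation}
Moreover $\phi_t\to f^*\phi_0$ locally uniformly over $B\setminus D$. There $\omega_0=\omega_B+dd^c\phi_0$ is a smooth K\"ahler metric with volume form proportional to $f_*(\Omega\wedge\bar\Omega)$ \cite{ST,Tos}.

We use the usual consequences of $\Ric\ge0$: volume comparison, the gradient estimate, and the Sobolev, mean value and weak Harnack inequalities for averaged integrals. None of these needs a lower volume bound; see \cite{SC}. We also use the following two theorems.

\begin{theorem}[Savin \cite{Sav}; compare {\cite[Section 3]{CS}}]\label{t:savin}
Let $\omega'$ range over a $C^\infty$-compact family of K\"ahler forms on the unit ball of $\CC^n$, and let $k\ge2$. There are $\e_0,C$ such that the following holds. If $\omega'+dd^cv>0$ is smooth, $(\omega'+dd^cv)^n=e^g\omega'^n$, and $\|v\|_{C^0}+\|g\|_{C^{k}}\le\e\le\e_0$, then $\|v\|_{C^k(B_{1/2})}\le C\e$.
\end{theorem}

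In collapsed regions we apply this on local universal covers.

\begin{theorem}[\cite{TY}, {\cite[Proposition 4.1]{HeinT}}]\label{t:tyh}
Let $\alpha_0$ be a complete K\"ahler metric on a surface, asymptotic with all derivatives to an ALF or ALG model end. Let $g$ decay exponentially with all derivatives. In the ALG case assume $\int(e^g-1)\alpha_0^2=0$. Then $(\alpha_0+dd^cv)^2=e^g\alpha_0^2$ has a smooth bounded solution with $\alpha_0+dd^cv$ uniformly equivalent to $\alpha_0$.
\end{theorem}

We call the sequence $x_j$ \emph{regular} if there are $r_j$ with $r_j^2\gg t/\Lambda$ such that
\[
r_j^2|\Rm|\le C\ \text{ on }B(x_j,r_j),\qquad \Vol B(x_j,r_j)=o(r_j^{2n}).
\]
A regular sequence has no bubble: the volume condition forces $\lambda_jr_j^2\to\infty$, and then the limit is flat. Also, two bubbles along the same sequence agree up to scaling, since otherwise one is a tangent space of the other. So it suffices to show that $x_j$ is regular or has one of the listed bubbles, and that these occur.

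\subsection{Two lemmas on potentials}

\begin{lemma}\label{l:stamp}
Let $\alpha$ and $\alpha'=\alpha+dd^cv$ be K\"ahler forms on a compact complex surface $S$ with boundary. Let $\fm\ge|\alpha'^2-\alpha^2|$ be a measure such that $\|\phi\|^2_{L^4(\fm)}\le A\int|d\phi|_\alpha^2\,\alpha^2$ whenever $\phi|_{\p S}=0$. Then
\[
\sup_S|v|\le\sup_{\p S}|v|+CA\,\fm(S)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $k\ge\sup_{\p S}|v|$ let $\phi=(\pm v-k)_+$. By Stokes' theorem,
\[
\int d\phi\wedge d^c\phi\wedge\alpha\le\int d\phi\wedge d^c\phi\wedge(\alpha+\alpha')\le\int\phi\,d\fm .
\]
So $(k'-k)\,\fm(\pm v>k')^{1/4}\le CA\,\fm(\pm v>k)^{3/4}$ for $k'>k$. Stampacchia's iteration gives the claim.
\end{proof}

Let $\mathcal C$ be $\RR^3$ or a flat two-dimensional cone, with radial function $\rho$. In the flat product $\mathcal C\times\CC^m$ put $P_r=\{\rho\le r,\ |w|\le r\}$, and call $\{\rho=0\}$ the axis. We consider K\"ahler manifolds $(M_j,\omega_j')$ with proper maps to $P_1$, and use the same notation for subsets and their preimages. Assume:
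\begin{itemize}
\item[(a)] Over compact sets off the axis, the diameters of the fibers tend to zero. On local universal covers, the metrics and maps converge smoothly to a product projection with Euclidean fibers.
\item[(b)] The map $w$ is holomorphic with $|dw|\le C$. There is a \emph{barrier}, that is, a function $\chi$ with $\Delta\chi\ge1$, $|dd^c\chi|\le C$ and $|\chi|\le C\rho^2+o(1)$.
\end{itemize}

\begin{lemma}\label{l:lin}
Let $\omega_j=\omega'_j+dd^cv_j$ be K\"ahler, with $|v_j|\le\e_j\to0$. Suppose that $\log(\omega_j^n/\omega_j'^n)=o(\e_j)$ uniformly, and also in $C^\infty_{\rm loc}$ off the axis. Then a subsequence of $\hat v_j=v_j/\e_j$ converges uniformly on $P_{1/2}$ to a harmonic function on $\mathcal C\times\CC^m$ of absolute value at most one.
\end{lemma}

\begin{proof}
By (a) and Theorem \ref{t:savin}, $\hat v_j$ converges off the axis to a harmonic function $\hat v$. It is bounded, so it extends continuously across the axis.

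Fix $|w_0|\le1/2$ and $K\ge32$. Put $\Xi=K\e_j(|w-w_0|^2-C_1\chi)$, with $C_1$ so large that $\Delta\Xi\le-K\e_j$. For large $j$ the forms $\omega_j'\pm dd^c\Xi$ are positive, and
\[
(\omega'_j+dd^c\Xi)^n<\omega_j^n<(\omega'_j-dd^c\Xi)^n .
\]
Hence, for every pluriharmonic $h$,
\begin{equation}\label{e:nomax}
\pm v_j-\Xi+h\quad\text{has no interior local maximum.}
\end{equation}
On $P'=\{\rho\le\sigma,\ |w-w_0|\le1/4\}$ this gives
\begin{equation}\label{e:nc}
\sup_{P'}(\pm\hat v_j-K|w-w_0|^2)\le\sup_{\p P'}(\pm\hat v_j-K|w-w_0|^2)+CK\sigma^2+o(1).
\end{equation}
Given $\eta>0$, choose $K$ so that $|\hat v-\hat v(0,w_0)|\le\eta+K|w-w_0|^2$ near the axis. Then choose $\sigma$ small with $CK\sigma^2\le\eta$. By \eqref{e:nc}, $|\hat v_j-\hat v(0,w_0)|\le2\eta+K|w-w_0|^2+o(1)$ on $P'$. This proves uniform convergence.
\end{proof}

Near the axis the proof uses only \eqref{e:nc}. In two later applications we verify \eqref{e:nc} directly.

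\section{Semistable fibers}\label{s:ss}

\subsection{Metrics close to Taub--NUT at a large scale}

Following \cite{LeB}, identify $\TN$ with $\CC^2_{x,y}$ by
\begin{equation}\label{e:tn}
u=xy,\qquad |x|^2=e^{2\mu}(\rho+\mu),\qquad |y|^2=e^{-2\mu}(\rho-\mu),\qquad \rho^2=|u|^2+\mu^2 .
\end{equation}
The Gibbons--Hawking potential is $V=1+1/(2\rho)$. The product metric on $\TN\times\CC^m$ is $dd^cK$, where
\[
K=\tfrac12\mu^2+\tfrac14|u|^2+\tfrac12\rho+\tfrac14|w|^2 .
\]
Its blow-downs satisfy (a) and (b) with $\mathcal C=\RR^3$. For a barrier, take a large multiple of $|u|^2$ and add a compactly supported function with large positive Laplacian at the origin.

\begin{proposition}\label{p:tn}
Let $R_j\to\infty$. Let $\omega_j=dd^c(K+v_j)$ be Ricci-flat K\"ahler on $P_{R_j}$, with $v_j=o(R_j^2)$ and $\omega_j^n=(1+o(1))(dd^cK)^n$. Let $y_j\in P_{R_j/2}$ satisfy $w(y_j)=0$. Along a subsequence, either $(\omega_j,y_j)$ converges smoothly to $\TN\times\CC^m$, or there are $r_j\to\infty$ such that the unit balls of $r_j^{-2}\omega_j$ at $y_j$ collapse with bounded curvature. If $y_j$ is the origin, the first case holds and $y_j$ converges to the origin.
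\end{proposition}

\begin{proof}
The function $g=\log(\omega_j^n/(dd^cK)^n)$ is pluriharmonic. After a scaling, $g(0)=0$. Consider the automorphisms
\[
\Phi(x,y,w)=(\lambda e^hx,\ \lambda e^{-h}y,\ Aw+bu),
\]
where $\lambda>0$ and $h$ is an affine function of $(u,w)$. They have constant Jacobian, so for a suitable constant $c$ the form $c\,\Phi^*dd^cK$ has the same volume form as $dd^cK$.

Along the flow $(e^sx,e^{-s}y)$ we have $\dot K=\mu$ and $\dot\mu=1/V\le1$. Along $(e^sx,e^sy)$ we have $\dot K=|u|^2+\rho$. Suppose that $\lambda-1$, $A-I$, $b$, $dh$ and $h(0)/R$ are $O(\e)$. Then on $P_R$,
\[
cK\circ\Phi-K=\mu\Rea h+\tfrac{c-1}2\mu^2+\tfrac14\big(c\lambda^4|u|^2+c|Aw+bu|^2-|u|^2-|w|^2\big)+O(\e^2R^2+\e R).
\]
To first order in $\e$, and modulo pluriharmonic polynomials in $(u,w)$, this realizes every harmonic polynomial of degree at most two on $\RR^3\times\CC^m$.

Put $\e=R^{-2}\sup_{P_R}|v|+C_*\sup_{P_R}|g|$. We claim that there are $\theta,\e_0,R_0,C_*$ with this property. If $\e\le\e_0$ and $R\ge R_0$, then for some $\Phi$ as above, $c^{-1}\Phi_*\omega_j$ has a potential for which the same quantity on $P_{\theta R}$ is at most $\e/2$.

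To see this, fix a small $\theta$ and take counterexamples with $\e\to0$ and $R,C_*\to\infty$. By Lemma \ref{l:lin}, $v/(\e R^2)$ converges to a harmonic function. Choose $\Phi$ to realize its Taylor polynomial of degree two. The new potential differs from $K$ by at most $(C\theta^3+o(1))\e R^2$ on $P_{\theta R}$. By the gradient estimate, $\sup|g|$ is multiplied by at most $C\theta$. This is a contradiction.

We iterate the claim from the initial value $\e_j\to0$. The total scaling is $1+o(1)$, and throughout $|w(y_j)|\le o(1)|u(y_j)|$. Choose $R_j'\to\infty$ with $\e_jR_j'^2\to0$. Stop when $\rho(y_j)>\theta R/4$ or $R\le R_j'$. In the first case, Theorem \ref{t:savin} at scale $R$ gives collapse with bounded curvature. In the second, $v\to0$ uniformly on $P_R$, so the metric is $C^k$-close to $dd^cK$ for every $k$. The two alternatives then correspond to $\rho(y_j)$ being bounded or tending to infinity.
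\end{proof}

\subsection{Splitting off the base directions}

Let $p$ be semistable, put $N=n-1$, and let $b\in\CC^N$ be coordinates on a small ball $U$ about $p$. We use the versal deformation of a cycle of rational curves. It shows that $M=f^{-1}(U)$ is the quotient, by the shift $i\mapsto i+\nu$, of the chain of charts
\[
M_i=\{x_iy_i=g_i(b)\},\qquad y_{i+1}=1/x_i,\qquad i\in\ZZ .
\]
Here $g_{i+\nu}=g_i$ and $g_i(0)=0$. Since $X$ is smooth, $dg_i\ne0$. In this section we write $\mathbf x=\mathbf x_j$ for the base points.

Put $V_0=-\sum_{i=1}^\nu\log|g_i|$ and $\log x_0=\ell+i\vartheta$. A smooth fiber has area $2\pi V_0$ for $d\ell\wedge d\vartheta$. The components of $f^{-1}(p)$ have $\omega_t$-areas $c_it$, with $c_i>0$ fixed and $\sum_{i=1}^\nu c_i=1$. Beyond this and $\Ric=0$, we use only
\begin{equation}\label{e:hyp}
|db|\le C,\qquad \diam M\le C,\qquad \omega_t^n/n!=t\kappa_j(b)\,d\mathrm{Leb}(b)\,d\ell\,d\vartheta ,
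\end{equation}
where $\kappa_j$ converges uniformly to a positive continuous function. Define
\[
T=-\sum_{i=1}^\nu\log\max\big(|g_i(f(\mathbf x))|,\sqrt t\big).
\]
Then $T\to\infty$ and $T\le\nu\Lambda/2$.

\begin{proposition}\label{p:ss}
Either $\mathbf x_j$ is regular, or $(X,2\pi Tt^{-1}g_t,\mathbf x_j)$ converges to $\TN\times\CC^m$. If the $\mathbf x_j$ are nodes of fibers, the second case holds and they converge to the origin.
\end{proposition}

Write $\varpi\,d\ell\wedge d\vartheta$ for the restriction of $\omega_t$ to the fibers. Let $Q$ be the Gram matrix of $db_1,\dots,db_N$, normalized to be $I$ for the Euclidean metric. By \eqref{e:hyp},
\begin{equation}\label{e:varpi}
\varpi=t\kappa_j\det Q\le Ct,\qquad\text{and the mean of $\varpi$ on a smooth fiber is } \frac t{2\pi V_0}.
\end{equation}

\begin{lemma}\label{l:split}
Let $r_0=\sqrt t\,\Lambda$. There are $r_1\in[r_0,r_0e^{\sqrt\Lambda}]$ and affine coordinates $\hat b$ centered at $f(\mathbf x)$, with $c\le|\hat b|/|b-f(\mathbf x)|\le C\sqrt\Lambda$, such that $M'=f^{-1}\{|\hat b|\le r_1\}$ has diameter at most $Cr_1$. On $M'$, the Gram matrix $\hat Q$ of $d\hat b$ satisfies
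\[
\hat Q\le(1+o(1))I,\qquad \varpi=(1+o(1))\frac t{2\pi T}\det\hat Q .
\]
\end{lemma}

\begin{proof}
Write $B_r=B(\mathbf x,r)$. Volume comparison gives $\Vol B_{r_0/2}\ge t^C\Vol M$, so $B_{r_0/2}$ meets a fiber with $V_0\le C\Lambda$. If $\varpi<t/(2\pi V_0)$ held on $B_{r_0}$ for this value of $V_0$, the fiber would lie in $B_{r_0}$ and have area less than $t$. Hence $\sup_{B_{r_0}}\det Q\ge c/\Lambda$.

For linear forms $\lambda$ on $\CC^N$ put $\|\lambda\|_r=\sup_{B_r}|d\lambda|$. These norms increase with $r$. For $r_0\le r\le r_0e^{\sqrt\Lambda}$, their unit balls have volume between $c$ and $C\Lambda$. By the pigeonhole principle there is $r_1\gg r_0$ in this range with $\|\cdot\|_{Kr_1}=(1+o(1))\|\cdot\|_{r_1}$ for every fixed $K\ge1$.

The function $|d\lambda|^2$ is subharmonic. Apply the weak Harnack inequality to $\|\lambda\|^2_{2Kr_1}-|d\lambda|^2$. It shows that $|d\lambda|^2/\|\lambda\|_{r_1}^2\to1$ in mean on $B_{Kr_1}$, uniformly in $\lambda$. Choose $\hat b$ orthonormal for the mean of $Q$ over $B_{r_1}$, whose eigenvalues lie in $[c/\Lambda,C]$. Then on each $B_{Kr_1}$ we have $\hat Q\le(1+o(1))I$, and $\hat Q\to I$ in mean.

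Next we show that for $y\in B_{Kr_1}$ the set $Z=\hat b(\bar B(y,r_1))$ has measure at least $cr_1^{2N}$, with $c$ independent of $K$. Scale so that $r_1=1$. On the Euclidean ball of radius $2$ about $\hat b(y)$, solve $\det\Phi_{i\bar j}=\eta$ with zero boundary values. Here $\eta\ge1_Z$ is smooth and positive, and close to $1_Z$ in $L^2$. The $L^2$ estimate \cite{CP} gives $|\Phi|\le C|Z|^{1/2N}$. On $B(y,1)$ we have $\Delta\Phi\ge c(\det\hat Q)^{1/N}$, and the last factor tends to $1$ in mean. Caccioppoli's inequality gives $\sup|\Phi|\ge c$, hence $|Z|\ge c$.

The set $M'$ is connected. If it is not contained in $B_{3Kr_1}$, it contains the centers of $K$ such balls at mutual distance at least $r_1$. By \eqref{e:varpi}, fibers with $V_0\le C\Lambda$ have diameter $O(r_0)$, and the other fibers lie over a set of measure $o(r_1^{2N})$. So the $K$ images are disjoint up to negligible sets. They lie in $\{|\hat b|\le3r_1\}$, so $K\le C$.

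Thus $B_{r_1/2}\subset M'\subset B_{Cr_1}$, and $\det\hat Q\to1$ in mean on $M'$. The ratio $\varpi/\det\hat Q$ is constant up to a factor $1+o(1)$. Each $g_i$ is asymptotically affine on $\{|\hat b|\le r_1\}$, so $V_0$ has mean $(1+o(1))T$ there. Now \eqref{e:varpi} determines the constant.
\end{proof}

\subsection{Proof of Proposition \ref{p:ss}}

Let $\omega=2\pi Tt^{-1}\omega_t$ and $\bu=(2\pi T/t)^{1/2}\hat b$. We work over $\{|\bu|\le RT\}$ for any fixed $R$, and take $L^q$ norms in the variable $\bu/T$.

The functions $\hat g_i=g_i/\sup_{|\bu|\le T}|g_i|$ converge to nonzero affine functions of $\bu/T$. So $E=1+\sum_{i=1}^\nu|\log|\hat g_i||$ is bounded in every $L^q$ with $q<\infty$, and
\[
(1-o(1))T\le V_0\le(1+o(1))T+CE .
\]

\emph{Step 1: local potentials.} Choose potentials $K_i$ for $\omega$ on $M_i$, compatible with the shift. Then $K_{i+1}-K_i$ is $-c_iT\log|x_i|$ plus the real part of a Laurent series in $x_i$. Let $p_i$ be the part of this series with positive exponents. The sum $\sum_{k\ge i}p_k$ converges on $M_i$, and adding its real part to $K_i$ removes $p_i$. The negative exponents are removed in the same way. To remove the constant terms, add functions of $b$ to the $K_i$ and apply an automorphism $x_i\mapsto e^{h(b)}x_i$. So we may assume
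\begin{equation}\label{e:Ki}
K_{i+1}=K_i-c_iT\log|x_i| .
\end{equation}
Consequently, for a fixed linear combination $e_i$ of the functions $\log|g_k|$, the function
\[
\varphi_i=K_i-\frac{T(\log|x_i|-e_i)^2}{2V_0}
\]
is invariant under the shift. It satisfies $|\varphi_i|\le C_j+CTV_0$, where $C_j$ may depend on $j$.

Multiply $x_i,y_i$ by constants to obtain $\hat x_i,\hat y_i$ with $\hat x_i\hat y_i=\hat g_i$ and $\log|\hat x_i|=\log|x_i|-e_i+O(E)$. Completing the square in \eqref{e:Ki} gives $\log|\hat x_i\hat y_{i+1}|=(c_i+o(1))T$. After renumbering, $\mathbf x$ therefore lies in $M_0$, with $\log|\hat x_0|\le\frac23c_0T$ and $\log|\hat y_0|\le\frac23c_{-1}T$. We now drop the index $0$ from $\varphi_0,\hat x_0,\hat y_0$.

\emph{Step 2: there is a pluriharmonic $h(\bu)$ with}
\begin{equation}\label{e:ssbase}
\big|\varphi-\tfrac14|\bu|^2-h\big|\le o(T^2)+CTE .
\end{equation}
Let $\varphi^+$ and $\varphi^-$ be the maximum and minimum of $\varphi$ on the fibers. By Lemma \ref{l:split}, the density of $\omega$ on a fiber lies in $[0,1+o(1)]$. Its mean is $T/V_0$. So the fiberwise Laplacian of $\varphi$ has mean square at most $C(1+o(1)-T/V_0)$. The fiber has flat diameter $O(V_0)$, and the elliptic estimate gives $T^{-2}(\varphi^+-\varphi^-)\to0$ in $L^1$.

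The form $\omega-dd^c\varphi$ vanishes on the local holomorphic sections $\log|x_0|=e_0+sV_0$, $s\in\RR$, which foliate the smooth part. We have $\omega\ge(1-\eta)dd^c|\bu|^2/4$ with $\eta\to0$. Hence $\varphi^+-(1-\eta)|\bu|^2/4$ is plurisubharmonic off $D$.

On the preimage of a complex line, the bound on $\hat Q$ shows that $\omega$ has volume form at most $(1+o(1))\,d\mathrm{Leb}\,d\ell\,d\vartheta$. Touching $\varphi$ from below by functions on the line, we find that the Laplacian of $\varphi^-$ along the line is at most $(1+o(1))V_0/T$. For large $C$ put
\[
\kappa^\pm=T^{-2}\Big(\varphi^\pm-\tfrac{1-\eta}4|\bu|^2\pm CT\sum_{i=1}^\nu\log|\hat g_i|\Big).
\]
Then $\kappa^+$ is plurisubharmonic across $D$. In the variable $\bu/T$, the Laplacian of $\kappa^-$ is bounded above by a function tending to zero in every $L^q$. Also $\kappa^+-\kappa^-\to0$ in $L^1$. It follows that $dd^c\kappa^+\to0$ weakly. After subtracting a pluriharmonic function, $\kappa^\pm\to0$ in $L^1_{\rm loc}$. The Euclidean mean value inequalities give $\kappa^+\le o(1)$ and $\kappa^-\ge-o(1)$, which is \eqref{e:ssbase}.

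\emph{Step 3: where $\log|\hat x|\le c_0T$ and $\log|\hat y|\le c_{-1}T$, we have}
\begin{equation}\label{e:trop}
K_0-h=\tfrac14|\bu|^2+\tfrac12\max(\log|\hat x|,\log|\hat y|,0)^2+o(T^2).
\end{equation}
If all $\hat g_i$ converge to constants, then $E$ is bounded and this is Step 2. Otherwise $T\ge\Lambda/3$.

Step 2 gives the upper bound with an extra term $C(TE+E^2)$. To remove it, use the submean property of $K_0-h$ on a small polydisc. Say $|\hat x|\ge|\hat y|$, and let $A=\max(|\hat x|,1)$. Take radii $\sigma A$ in $\hat x$, $\sigma/A$ in $\hat y$, and $\sigma T$ in the remaining base directions. If $\hat g_0$ tends to a constant, use the coordinates $(\hat x,\bu)$ instead. On this polydisc the right side of \eqref{e:trop} varies by $O(\sigma T^2)$, and $E^2$ has mean at most $C(\sigma)$. Let $\sigma\to0$ slowly.

For the lower bound, take $0\le s\le c_0$ and consider on the whole chain
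\[
G=\tfrac14|\bu|^2+h+sT\log|\hat x|-\tfrac12s^2T^2-K_0 .
\]
On $M_i$, the function $x_k$ is holomorphic for $k\ge i$, and $1/x_k$ is holomorphic for $k<i$. So \eqref{e:Ki} shows that $dd^cG\ge-\omega$ everywhere, and that $G\to-\infty$ at both ends of the chain. Let $G'$ be the maximum of $0$ and all shifts of $G$. It is a continuous function on $M$ with $\Delta_\omega G'\ge-C$. Completing the square in \eqref{e:ssbase} gives $G'\le o(T^2)+CTE$.

By Lemma \ref{l:split} and volume comparison, an $\omega$-ball of radius $\sqrt T$ has volume at least $e^{-C\sqrt\Lambda}\Vol M'$. The mean of $e^{E/C}$ on $M'$ is at most $e^{C\sqrt\Lambda}$. By Jensen's inequality, $E$ has mean $O(\sqrt\Lambda)=o(T)$ on the ball. The mean value inequality for $\omega$ now gives $G'\le o(T^2)$, uniformly in $s$. Take $s=T^{-1}\log^+|\hat x|$, and argue symmetrically for $\hat y$. This proves \eqref{e:trop}.

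\emph{Step 4.} If $\hat g_0$ tends to a constant, then \eqref{e:trop} compares $\omega$ with flat $\CC^N\times\CC^*$ at scale $T$. By Theorem \ref{t:savin}, $\mathbf x_j$ is regular.

Otherwise choose asymptotically orthonormal coordinates $(u,w)$ on the base, with $u$ a multiple of $\hat g_0$ and $w(\mathbf x)=0$. Multiply $\hat x,\hat y$ by a constant comparable to $\sqrt T$, so that their product is $u$. By \eqref{e:tn}, the maximum in \eqref{e:trop} is $|\mu|+O(\log T)$. Thus $\omega=dd^c(K+o(T^2))$, and the volume forms agree up to a factor $1+o(1)$. If $\rho(\mathbf x)\ge cT$, then $\mathbf x_j$ is regular by Theorem \ref{t:savin}. If $\rho(\mathbf x)=o(T)$, apply Proposition \ref{p:tn} with $R_j=cT$. \qed

\section{Approximation by semi-flat metrics}\label{s:base}

\subsection{Semi-flat potentials}

Let $p$ be cuspidal, or a Kodaira point not of type $\I_\nu$. The fiber has a reduced component, so $f$ has a section $\Sigma$ over a small polydisc $U$. We obtain a Weierstrass model $y^2=x^3+a_4x+a_6$, with discriminant $\fd=4a_4^3+27a_6^2$. It is smooth, or locally the product of a rational double point with a ball, and $f^{-1}(U)$ is its crepant resolution. Kodaira's classification (see \cite{Nak}) leaves three cases.
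\begin{itemize}
\item[(F)] \emph{Finite monodromy.} Here $\fd$ is a unit times $z^e$, with $e\in\{2,3,4,6,8,9,10\}$. The coefficients $a_4,a_6$ vanish on $\{z=0\}$ to orders at least $e/3$ and $e/2$. Put $\beta=1-e/12$.
\item[(C)] \emph{Cuspidal.} Since $X$ is smooth, we may take $a_6=z$. Then $a_4(p)=0$ and $a_4(0,\cdot)\not\equiv0$. Put $e=2$ and $\beta=5/6$.
\item[(D)] \emph{Type $\I_\nu^*$, $\nu\ge1$.} Choose $z$ so that the Tate parameter is $z^\nu$. Then $f^{-1}(U)$ is the product of a fixed elliptic surface $S$ with a ball in $\CC^m$. Put $\beta=1/2$.
\end{itemize}

Over $U\setminus D$, write the fibers as $\CC_\varsigma/(\ZZ+\tau\ZZ)$ with origin $\Sigma$, and set
\[
\osf=dd^c\frac{(\Ima\varsigma)^2}{2\Ima\tau}.
\]
This form is semipositive of rank one, with area one on the fibers. It is the curvature of the N\'eron metric on $\mathcal O(\Sigma)$. The N\'eron weight differs from a smooth weight by $O(1+|\log|\fd||)$. This follows from Tate's limit formula, because the quartics defining the duplication map have resultant proportional to $\fd^2$; see also \cite{Sil}.

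Choose a vertical $\RR$-divisor $\mathcal E$, disjoint from $\Sigma$, such that $\Sigma+\mathcal E$ and $\omega_X$ have equal degrees on the components of $f^{-1}(p)$. After shrinking $U$, their difference is represented by an exact real $(1,1)$-form. Such a form is the curvature of a topologically trivial line bundle. Tensoring $\mathcal O(\Sigma)$ with this bundle replaces $\Sigma$ by another section. With that section as origin,
\[
\omega_X=\osf+dd^c\sn,\qquad |\sn|\le C(1+|\log|\fd||).
\]
Up to a smooth function, $\sn$ is determined by the N\'eron metric and $\mathcal E$. Hence
\[
\omega_t=t\osf+dd^c\varphi,\qquad |\varphi|\le C+Ct|\log|\fd||,
\]
and $\varphi$ converges off $D$ to a bounded potential $\varphi_0$ of $\omega_0$. For a strictly plurisubharmonic function $\Psi$ on the base,
\begin{equation}\label{e:ratio}
\frac{\omega_t^n}{(t\osf+dd^c\Psi)^n}=\frac{c_tF}{\det\Psi_{i\bar j}},\qquad c_t\to1,\qquad F=\det(\varphi_0)_{i\bar j}=|k|^2\cA(a_4,a_6).
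\end{equation}
Here $k$ is a holomorphic unit, and $\cA$ is the area of the fiber for $dx/y$. The function $\cA$ is smooth where $\fd\neq0$, and
\[
\cA(\lambda^4a_4,\lambda^6a_6)=|\lambda|^{-2}\cA(a_4,a_6),\qquad \cA\le C|\fd|^{-1/6}.
\]

Let $\psi=\beta^{-2}|z|^{2\beta}$ in cases (F) and (C), and $\psi=4|z|(2-\log|z|)$ in case (D). Put $\rho=\sqrt\psi$ and $w_j=w(f(x_j))$, and let $P_r=\{\rho\le r,\ |w-w_j|\le r\}$. To \emph{rescale by $r$} means to divide potentials by $r^2$ and to map $P_r$ affinely to a fixed domain. As $r\to0$, the rescaled $\psi$ tends to a multiple of $|z|^{2\beta}$.

Fix a large constant $K$, and put $s(w)=s_0+K|w-w_j|^{5/4}$, where
\[
s_0=K\big(\sqrt t+|a_4(0,w_j)|^{5/4}\big)\ \text{ in (F), (C)},\qquad s_0=t^{1/3}\ \text{ in (D)}.
\]
On $P_r^\circ=P_r\cap\{\rho\ge s(w)\}$, the function $|\fd|$ is comparable to a power of $|z|$. The homogeneity of $\cA$ gives constants $\gamma_j\to\gamma>0$ such that, on $P_r^\circ$,
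\begin{equation}\label{e:Ferr}
\frac{c_tF}{\gamma_j\psi_{z\bar z}}=1+O\big(r^{1/3}+(\bar s/\rho)^{4/5}\big),\qquad \bar s=s_0+Kr^{5/4}.
\end{equation}
The same bound holds for rescaled derivatives off the axis. In case (D), the logarithm of this ratio is pluriharmonic and $O(r)$.

A \emph{model} is a function
\[
\Psi=H(w-w_j)+a\psi+h,\qquad a=\gamma_j/\det H,
\]
with $H$ a positive Hermitian form and $h$ pluriharmonic. The form $H$ will stay in a compact set. If $r\to0$ and $r\gg s_0$, the rescalings of $t\osf+dd^c\Psi$ satisfy condition (a) of Section \ref{s:prelim}.

By \eqref{e:global}, $|dw|\le C$. So on every slice
\begin{equation}\label{e:slicevol}
\omega_t^2\le CtF\,\osf\wedge i\,dz\wedge d\bar z .
\end{equation}

\begin{lemma}\label{l:slice}
Let $\Psi$ be a model, fix $w$, and let $\sigma\ge s(w)$. On the part $\{\rho\le\sigma\}$ of the slice,
\[
\pm(\varphi-\Psi)\le\max_{\rho=\sigma}\pm(\varphi-\Psi)+C\sigma^2+Ct\log\frac{\max_{\rho=\sigma}|\fd|}{|\fd|}.
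\]
The last term is at most $C\sigma^2$ where $\rho\ge s(w)$.
\end{lemma}

\begin{proof}
On the slice, $\Psi=h+O(\sigma^2)$ with $h(z)$ harmonic. Solve $\Phi_{z\bar z}=F$ on the disc with zero boundary values. After rescaling by $\sigma$, the function $F$ is bounded in $L^q$ for some $q>1$. Hence $|\Phi|\le C\sigma^2$.

For large $C$, the function $\varphi-h+Ct\log|\fd|$ tends to $-\infty$ at the singular fibers. It has no interior maximum, because $\omega_t>0$ and $\osf$ is degenerate. Likewise $\varphi-h-Ct\log|\fd|-C\Phi$ tends to $+\infty$ there, and it has no interior minimum by \eqref{e:slicevol}. The last assertion follows from $s(w)^2\ge t$.
\end{proof}

\subsection{A tangent cone of the limit metric}

\begin{lemma}\label{l:c11}
We have $(\varphi_0)_{z\bar z}\le CF$. In cases (F) and (D), $|\p_{w_k}|_{\omega_0}\le C$. In case (C), put $\lambda=(|a_4|^6+|z|^4)^{1/24}$. Then $|\p_{w_k}|^2_{\omega_0}\le C(1+\lambda^4F)$.
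\end{lemma}

\begin{proof}
Since $\omega_0\ge c\,\omega_B$, the determinant equation gives $\omega_0\le CF\omega_B$. This proves the first bound.

By Theorem \ref{t:savin}, $\omega_t=(1+o(1))(t\osf+\omega_0)$ locally off $D$. So the Sobolev inequality for $\omega_t$, with normalized volume, passes to $\omega_0$ for functions supported in $U\setminus D$. Cutoff functions on $U$ have bounded $\omega_0$-gradient. Suppose that $v\ge0$ satisfies $\Delta_{\omega_0}v\ge-C$ off $D$, and that $v=o(|\log|\fd||)$ near $D$. Apply Moser iteration to $(v+C\varphi_0+\eta\log|\fd|)_+$ and let $\eta\to0$. On smaller polydiscs this gives
\begin{equation}\label{e:mv}
\sup v\le C+C\int_UvF .
\end{equation}

In cases (F) and (D), let $v$ be $\e^{-2}$ times the mean of $\varphi_0(z,w+\zeta e_k)-\varphi_0(z,w)$ over $|\zeta|=\e$. It is nonnegative, and bounded for fixed $\e$. The $w$-derivatives of $\log F$ are bounded, so concavity of $\log\det$ gives $\Delta_{\omega_0}v\ge-C$. Moving the difference operator onto a cutoff function gives $\int v\,dw\le C$ for each $z$. Since $F\le C\psi_{z\bar z}$, \eqref{e:mv} yields $v\le C$. Now let $\e\to0$.

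In case (C) we use two holomorphic vector fields:
\begin{align*}
W_1&=\p_{w_k}&&\text{on }U_1=\{|z|^2>|a_4|^3\},\\
W_2&=\p_{w_k}+\frac{3z\,\p_{w_k}a_4}{2a_4-3z\,\p_za_4}\,\p_z&&\text{on }U_2=\{|z|^2<4|a_4|^3\}.
\end{align*}
They satisfy $|W_i|\ge c$, and $|W_2-\p_{w_k}|^2\le C\lambda^4F$. On $U_1$ we have $F\le C\lambda^{-2}$. So $\log|W_1|^2-\log|W_2|^2=O(\lambda)$ on $U_1\cap U_2$.

Bochner's formula bounds $\Delta_{\omega_0}\log|W_i|^2$ below by a negative multiple of $\Ric(W_i,\bar W_i)/|W_i|^2$. The Ricci form is $-i\p\bar\p\log\Ima\tau$. It vanishes on $W_2$, which is tangent to the level sets of the $j$-invariant. By homogeneity, $\Ric(W_1,\bar W_1)\le C\lambda^{-8}$ on $U_1$. On the other hand $|dz|^2\ge c/F$, so $\Delta_{\omega_0}|z|^{1/6}\ge c\lambda^{-9}$ on $U_1$.

Let $\theta$ be a smooth function of $|z|^2/|a_4|^3$, equal to $-1$ on $[0,2]$ and to $1$ on $[3,\infty]$. As a function of $(a_4,z)\in\CC^2$, $\lambda$ is plurisubharmonic, and strictly so off the axes. By homogeneity, $\lambda(1+\eta\theta)$ is plurisubharmonic for small $\eta>0$. For large $A$, the functions
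\[
G_1=\log|W_1|^2+A\lambda(1+\eta\theta)+A|z|^{1/6},\qquad G_2=\log|W_2|^2+A\lambda+A|z|^{1/6}
\]
are therefore subharmonic off $D$. Also $G_1<G_2$ near $\p U_1$, and $G_2<G_1$ near $\p U_2$. So $v=\max(G_1,G_2,0)$ is subharmonic on $U\setminus D$, and $v\le C+\log F$.

Let $Z=\{a_4=z=0\}$. The fibers over $D\setminus Z$ are nodal, so $v=o(|\log|\fd||)$ locally near $D\setminus Z$. Moreover $F\in L^4$, and $v\in L^q$ for all $q<\infty$. The $\e$-neighborhood of $Z$ has measure $O(\e^4)$, so $\e^{-2}\int v^qF\to0$ over it. Thus $Z$ can be cut off in the Moser iteration, and \eqref{e:mv} gives $v\le C$. This proves the last bound.
\end{proof}

\begin{lemma}\label{l:cone}
There are a positive Hermitian form $H_0$ and scales $r_k\to0$ with this property. After rescaling by $r_k$ about $p$ and subtracting pluriharmonic functions, $\varphi_0-H_0(w)-a_0\psi$ tends to zero locally uniformly off $\{z=0\}$. Here $a_0=\gamma/\det H_0$.
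\end{lemma}

\begin{proof}
By Lemma \ref{l:c11}, the rescaled forms $\omega_0$ have coefficients bounded in $L^q_{\rm loc}$ for some $q>1$. Off $\{z=0\}$ they are asymptotically bounded by a fixed multiple of the cone metric. Their determinants converge smoothly there. By the Evans--Krylov estimate, a subsequence converges to a Ricci-flat metric $\omega_1$ which is uniformly equivalent to the cone metric.

For $\omega_1$, the functions $|dw_k|^2$ and $|\p_{w_k}|^2$ are bounded and subharmonic. They are subsolutions across the axis, which has capacity zero. By the weak Harnack inequality, they converge in mean to constants under a second blow-up. In the second limit $\omega_2$, Bochner's formula shows that $dw_k$ and $\p_{w_k}$ are parallel.

Hence the coefficients $g_{w_k\bar w_l}$ are constant, and $g_{z\bar w_k}dz$ is parallel. So $g_{z\bar w_k}$ is holomorphic, and its modulus is a multiple of $|z|^{\beta-1}$. As $0<\beta<1$, it vanishes. The determinant then fixes $g_{z\bar z}$. A diagonal sequence gives weak convergence of currents, including across the axis. The potentials can be chosen to converge in $L^1_{\rm loc}$, and hence locally uniformly off the axis.
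\end{proof}

\subsection{Propagation to smaller scales}

We fix $H_0$, which does not depend on $t_j$ or $x_j$. Put $\kappa=1/10$.

\begin{proposition}\label{p:iter}
There are $R_0$ and $\bar r_j\to0$, with $\bar r_j\ge\max(1/\Lambda,4\rho(x_j))$ and $\bar r_j\gg s_0$, such that the following holds. For $R_0s_0\le r\le\bar r_j$ there is a model $\Psi_r$ with
\[
\sup_{P_r^\circ}|\varphi-\Psi_r|\le\big(o(1)(r/\bar r_j)^\kappa+C(s_0/r)^\kappa\big)r^2,\qquad |H_r-H_0|\le o(1)+C(s_0/r)^\kappa .
\]
The pluriharmonic parts of the $\Psi_r$ differ by polynomials of degree at most two. In particular, $x_j$ is regular if $\rho(x_j)/s_0\to\infty$.
\end{proposition}

\begin{proof}
Let $\bar r_j$ run sufficiently slowly through the scales of Lemma \ref{l:cone}. That lemma and Lemma \ref{l:slice} give the estimate at $r=\bar r_j$.

Put $e(r)=r^\kappa+(s_0/r)^\kappa$. We claim that there are $\theta,\e_0,C_*$ with this property. Suppose that $|\varphi-\Psi|\le\e r^2$ on $P_r^\circ$ and $C_*e(r)\le\e\le\e_0$. Then some model $\Psi'$ with $|H'-H|\le C\e$ satisfies $|\varphi-\Psi'|\le\theta^{3/20}\e(\theta r)^2$ on $P^\circ_{\theta r}$. The proposition follows by summing geometric series, and its last assertion follows from Theorem \ref{t:savin} with $r=4\rho(x_j)$.

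Fix a small $\theta$, and take counterexamples with $\e\to0$ and $e(r)=o(\e)$. Let $v=\varphi-\Psi$ and $\sigma_0=\sqrt{r\bar s}$. By \eqref{e:ratio} and \eqref{e:Ferr}, the volume error is $O(e(r))$ on $\{\rho\ge\sigma_0\}$. So \eqref{e:nomax} holds there, with a multiple of $\psi$ as barrier. Apply it with $h=C\sigma_0^2\log|z|$. If $C$ is large, Lemma \ref{l:slice} shows that on each slice the maximum over $\rho=\sigma_0$ is smaller than the maximum over $\rho=2\sigma_0$. The inner boundary therefore does not contribute. The oscillation of $h$ is $O(\sigma_0^2\log(r/\sigma_0))=o(\e r^2)$. Lemma \ref{l:slice} also controls $\{s(w)\le\rho\le\sigma_0\}$, with error $O(\sigma_0^2)$.

Thus \eqref{e:nc} holds on $P_r^\circ$. As in Lemma \ref{l:lin}, $v/(\e r^2)$ converges uniformly on $P^\circ_{r/2}$ to a bounded harmonic function $\hat v$.

Homogeneous harmonic functions on the cone have degrees $k/\beta+l$ with integers $k,l\ge0$, where $k$ is the angular frequency in $z$. For our values of $\beta$, no such degree lies in $(2,11/5)$. Separation of variables gives, on $P_\theta$,
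\begin{equation}\label{e:expand}
\hat v=h_1+H_1(w)+a_1\rho^2+O(\theta^{11/5}),\qquad \operatorname{tr}_HH_1+a_1/a=0 .
\end{equation}
Here $h_1$ is a pluriharmonic polynomial of degree at most two, and $H_1$ is Hermitian. The model with Hermitian form $H+\e H_1$, and pluriharmonic part corrected by $h_1$, has error at most $(C\theta^{11/5}+o(1))\e r^2$. This is a contradiction for small $\theta$.
\end{proof}

\section{Singular fibers with finite monodromy}\label{s:finite}

\subsection{The ALG models}

Consider cases (F) and (C). Put $s=\sqrt t$, unless $t^{-2/5}|a_4(0,w_j)|\to\infty$, in which case put $s=|a_4(0,w_j)|^{5/4}$. Then $s$ is comparable to $s_0$, and by Proposition \ref{p:iter} we may assume $\rho(x_j)\le Cs$.

Divide the metric by $s^2$, and substitute
\[
(z,\ w-w_j,\ x,\ y)\ \mapsto\ (s^{1/\beta}z,\ sw,\ \lambda^2x,\ \lambda^3y),\qquad \lambda^{12}=s^{e/\beta}.
\]
The fibers now have area $t'=t/s^2$, and either $t'=1$ or $t'\to0$. The Weierstrass coefficients converge to functions of $z$ alone. In case (F) they are monomials. In case (C) the limit is $y^2=x^3+cx+z$, with $c=\lim s^{-4/5}a_4(0,w_j)$.

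Let $\cG\to\CC$ be the resolved limit surface. The type of the rational double point does not change in the limit. So the rescaled fibrations converge smoothly on compact sets to $\cG\times\CC^m$, together with $\Sigma$ and $\mathcal E$. After changing them by smooth functions, the functions $\sn$ converge as well, and so do the smooth forms $\osf+dd^c\sn$.

Let $F_\infty(z)$ be the limit of the rescaled $F/\gamma$. It equals $\psi_{z\bar z}$ in case (F), and $\psi_{z\bar z}+O(|z|^{-1})$ at infinity in case (C). Choose $\psi_\infty$ with $(\psi_\infty)_{z\bar z}=F_\infty$ and $\psi_\infty=\psi+O(1+\rho^{3/2})$.

\begin{lemma}\label{l:alg}
There is an ALG hyperk\"ahler metric $\alpha=\osf+dd^c\psi_\alpha$ on $\cG$ such that $\psi_\alpha-\sn$ is smooth, $\psi_\alpha=a_0\psi_\infty+O(\log\rho)$ at infinity, and $\alpha^2=(\osf+a_0dd^c\psi_\infty)^2$.
\end{lemma}

\begin{proof}
This is the construction of Hein \cite{Hein}. The divisor $\Sigma+\mathcal E$ is relatively ample, so we may assume that $\osf+dd^c\sn$ is K\"ahler over a large disc. Cut off $\sn$ by a function of $z$, which preserves positivity on the fibers. Add the pullback of a positive form on $\CC$ which is large on the disc and equals $a_0dd^c\psi_\infty$ near infinity. Since $dd^c\psi_\infty$ has infinite area, we can adjust this form on a wide annulus to meet the integral condition of Theorem \ref{t:tyh}. That theorem gives a bounded correction $v$. Theorem \ref{t:savin} gives $|\nabla^kv|=O(\rho^{-k})$, so the metric is ALG.
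\end{proof}

This metric is not flat, since $\cG$ contains a rational curve. As a barrier we take $C(1+|z|^2)^\beta$, plus a compactly supported function with large positive Laplacian on the critical set of $z$.

\subsection{A Liouville theorem}

Put $\Psi_\infty=H_0(w)+\psi_\alpha$ if $t'=1$, and $\Psi_\infty=H_0(w)+a_0\psi_\infty$ if $t'\to0$.

\begin{proposition}\label{p:liou}
If $t'=1$, the rescaled metrics converge smoothly to the product of $(\cG,\alpha)$ and $(\CC^m,H_0)$. If $t'\to0$, then modulo pluriharmonic functions the rescaled $\varphi$ converges to $\Psi_\infty$, locally uniformly off the limiting discriminant.
\end{proposition}

\begin{proof}
Let $v_j=\varphi-\Psi_\infty$. When $t'=1$, we interpret this by transplanting the smooth function $\psi_\alpha-\sn$, so that $v_j$ is smooth. Subtract the pluriharmonic part of one model from Proposition \ref{p:iter}. For each large $R$, that proposition gives pluriharmonic quadratic polynomials $h_{j,R}$, bounded as $j\to\infty$, with
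\[
|v_j-h_{j,R}|\le CR^{2-\kappa}\qquad\text{on }P_R\cap\{\rho\ge C\}.
\]
If $t'=1$, this extends to all of $P_R$, by \eqref{e:slicevol} and Lemma \ref{l:stamp} on the slices. If $t'\to0$, it extends with an error $Ct'|\log|\fd||$, by Lemma \ref{l:slice}.

Let $v^*$ and $v_*$ be the upper and lower limits of $v_j$ along convergent sequences of points. If $t'\to0$, we regard them as functions on the base minus the discriminant. They are bounded on bounded sets. Put
\[
\mathcal N(R)=\inf_h\sup_{P_R}\max(v^*-h,\ h-v_*)\le CR^{2-\kappa},
\]
where $h$ ranges over pluriharmonic quadratic polynomials. We claim that for some $\theta<1$ and all large $R$,
\begin{equation}\label{e:decay}
\mathcal N(\theta R)\le\theta^{2-\kappa/2}\mathcal N(R).
\end{equation}

Take counterexamples $R\to\infty$, rescale by $R$, and put $\e=\mathcal N(R)/R^2\to0$. Over compact sets off the axis, Theorem \ref{t:savin} applies to $v_j$. There $v^*=v_*$ is a smooth solution of the limit equation. For fixed $R$, the volume error tends to zero as $j\to\infty$. So \eqref{e:nomax} holds for $v_j$ when $j$ is large, and \eqref{e:nc} passes to $v^*$ and $-v_*$. When $t'\to0$, we use the barrier $C\psi_\infty$, and keep the maximum away from the limiting discriminant by adding $\eta\log|\fd_\infty|$ with $\eta\to0$.

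As in Lemma \ref{l:lin}, the normalized functions $v^*-h$ and $v_*-h$ converge uniformly to one harmonic function. By \eqref{e:expand}, it is pluriharmonic up to $O(\theta^2)$ on $P_\theta$. This proves \eqref{e:decay}.

Iterating \eqref{e:decay} from infinity gives $\mathcal N\equiv0$. So $v_j$ converges locally uniformly to a pluriharmonic function. When $t'=1$, Theorem \ref{t:savin} gives smooth convergence.
\end{proof}

It remains to finish the case $t'\to0$. Here $|c|=1$, and $\cG$ has two nodal fibers. Away from them, Theorem \ref{t:savin} shows that the metrics collapse with bounded curvature to $dd^c\Psi_\infty$. So $x_j$ is regular unless it approaches a nodal fiber.

Near a nodal fiber we apply Proposition \ref{p:ss}, with $\nu=1$ and with $t'$ in place of $t$. Only the diameter bound in \eqref{e:hyp} needs proof. Fix a point $y$ over a regular value. If the diameter were unbounded, then for any $A$ there would be $y'\in M$ at distance $A$ from $y$. The ball $B(y',1)$ has bounded $w$-coordinate. It also has bounded $z$-coordinate, by the convergence on the regular part. Its volume is at least $c(A)t'$, so it contains a point over a fixed compact set of regular values. That point is within distance $C+o(1)$ of $y$, with $C$ independent of $A$, because bounded sets have finite diameter for $dd^c\Psi_\infty$. This is impossible for large $A$.

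Thus $x_j$ is regular, or $2\pi Tt^{-1}g_t$ converges to $\TN\times\CC^m$ for some $T\le\frac12|\log t'|\le\frac12\Lambda$.

\section{Singular fibers of type $\I_\nu^*$}\label{s:star}

In case (D), write $z=\zeta^2$. The surface $S$ is obtained from the $\I_{2\nu}$ surface with fibers $\CC^*_\xi/(\zeta^{2\nu})^\ZZ$ by dividing by $(\zeta,\xi)\mapsto(-\zeta,\xi^{-1})$ and resolving. The map $\xi\mapsto i^\nu\zeta^\nu\xi$ exchanges the two ends of the fiber, so we describe only one end.

\subsection{The Atiyah--Hitchin cores}

Let $Y$ be the minimal resolution of the quotient of $\CC\times\CC^*$ by the same involution. Its fiber over $z=0$ is $C_++C_-+2C_0$, where $C_\pm$ lies over $\xi=\pm1$. Over a disc, $Y\to S$ is a local biholomorphism taking $C_\pm$ to the terminal components.

The quotient has coordinates $x=\xi+\xi^{-1}$, $y=\zeta(\xi-\xi^{-1})$ and $z$. The invariant functions
\begin{equation}\label{e:prime}
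\zeta'=\zeta\,\frac{\xi+1}{\xi-1},\qquad \xi'=\xi(1+\xi^{-1})^2
\end{equation}
satisfy $d\zeta'\wedge d\log\xi'=d\zeta\wedge d\log\xi$, and
\[
x=\xi'-2,\qquad y=\zeta'(\xi'-4),\qquad z=\zeta'^2(1-4/\xi').
\]
These expressions are regular on the toric surface with charts $(\xi'/\zeta',\zeta'^2/\xi')$ and $(\xi',\zeta'/\xi')$. The resulting birational morphism is crepant, so it lifts to an open embedding in $Y$. Put $y_k=\xi'/\zeta'^k$. The toric divisors on which $y_1$ and $y_0$ are generically units map to $C_-$ and $C_0$. The surfaces
\[
Y_1=Y\setminus C_0=\{x^2-4=zy_1^2\},\qquad Y_2=Y\setminus(C_0\cup C_-)=\{y_1^2=y_2(4+zy_2)\}
\]
are affine.

We recall the Legendre form of the Gibbons--Hawking ansatz \cite{HKLR,LeB}. Let $L(u,\mu)$ satisfy $V=L_{\mu\mu}>0$ and $\Delta_uL<0$. Put $\log|\xi|=L_\mu$ and $K=\mu L_\mu-L$. Then $dd^cK$ is K\"ahler in $(u,\log\xi)$, and its volume form is $-\Delta_uL/V$ times the Euclidean one. For harmonic $L$ it is the Gibbons--Hawking metric with potential $V$.

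Suppose that $L-(k\mu+c)\log|u|$ is smooth near a segment of $\{u=0\}$, where $k\in\ZZ$. Then the metric and $K+c\log|u|$ are smooth in the coordinates $(u,\xi u^{-k})$. A pole of $V$ of the form $1/(2r)$ lowers $k$ by one. It gives a smooth point, the origin of the chart $(\xi u^{1-k},u^k/\xi)$.

We map such regions to $Y$ as follows, with $\zeta$ a multiple of $u$. Near $\xi=\infty$, the inverse of \eqref{e:prime} has the form $(\zeta,\xi)\mapsto(\zeta e^{h_1},\xi e^{h_2})$, with $h_i(\xi)=O(1/\xi)$. Let $\eta$ be a cutoff function whose differential is supported where $|\xi|$ is large. Put
\begin{equation}\label{e:iota}
\iota=(\zeta e^{\eta h_1},\ \xi e^{\eta h_2}),
\end{equation}
and extend $\iota$ over $\{\eta=1\}$ by the toric embedding. Then $\iota$ is holomorphic and volume preserving, up to errors $O(1/|\xi|)$ on the support of $d\eta$.

For $k=1,2$ and $r^2=|u|^2+\mu^2$ large, take
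\[
L_k=\tfrac12\mu^2-\tfrac14|u|^2-k\big(\mu\operatorname{arcsinh}(\mu/|u|)-r\big).
\]
Then $V=1-k/r$ and $K=K_k=\frac12\mu^2+\frac14|u|^2-kr$. Divide by the involution, so that $\mu\ge0$. Let $\zeta=u$, and let $\eta$ be a function of $|u|/\mu$ which equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty]$.

\begin{lemma}\label{l:ah}
The map $\iota$ identifies this end with the complement of a compact set in $Y_k$. There is a complete hyperk\"ahler metric on $Y_k$ with a global potential equal to $K_k\circ\iota^{-1}+v$ on the end, where $|\nabla^lv|=O(r^{-1-l})$. It is the Atiyah--Hitchin metric \cite{AH} for $k=2$, and its double cover for $k=1$.
\end{lemma}

\begin{proof}
On the support of $d\eta$ we have $|\xi|\ge e^{cr}$, so $\iota$ is a local diffeomorphism. It is proper, since $|z|+|y_k|\to\infty$. A point with $\xi=i$ and $|z|$ large has exactly one preimage. As $Y_k$ has one end, the first assertion follows.

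The function $K_k\circ\iota^{-1}$ is a strictly plurisubharmonic exhaustion of the end, with exponentially small volume error. Since $Y_k$ is Stein, its restriction to a smaller end extends to a strictly plurisubharmonic function on $Y_k$. Theorem \ref{t:tyh} gives a bounded correction $v$, and Theorem \ref{t:savin} gives $|\nabla^lv|=O(r^{-l})$. So the circle average of $v$ is bounded and has Euclidean Laplacian $O(r^{-4})$. Hence $v$ is a constant plus $O(r^{-1})$, and Theorem \ref{t:savin} gives the derivative bounds.

The metric has curvature $O(r^{-3})$ and is ALF of type $D_{2-k}$. The holomorphic form is exact, because it is scaled by the $\CC^*$-action on $\zeta$. So all three K\"ahler forms are exact. By the Torelli theorem of Chen and Chen \cite{CC}, an ALF space of given type is determined by these classes and its circle length. This identifies the metric.
\end{proof}

\subsection{A model metric on the surface}

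Choose $0\le m_1<\dots<m_{\nu+4}\le1/2$ as follows. The terminal components at the first end have $\omega_X$-areas $m_2\pm m_1$. The double components have areas $m_{i+1}-m_i$, for $2\le i\le\nu+2$. At the second end we use the symmetric rule about $1/2$. Thus $m_1=0$ exactly when the first two terminal areas agree. Replacing $\xi$ by $-\xi$ in \eqref{e:prime} if necessary, we take $C_+$ to be the larger one.

Let $a$ lie in a compact subset of $(0,\infty)$. Put
\[
\delta^2=\frac{\nu t}{32\pi a},\qquad u=\zeta/\delta,\qquad T=-2\nu\log\delta=\nu\Lambda+O(1).
\]

\begin{proposition}\label{p:model}
Over a fixed disc, $S$ carries a K\"ahler form $\alpha=t\osf+dd^c\psi_\alpha$ with the following properties.
\begin{enumerate}
\item We have $\alpha^2=(t\osf+a\,dd^c\psi)^2$. The function $\varphi-\psi_\alpha$ is smooth, and $\psi_\alpha=a\psi+O(t\Lambda)$ for $|u|\ge1$.
\item On $\{\rho\le t^{1/5}\}$ there is a barrier with $|\chi|\le C(\rho^2+t)$.
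\item On the same set, $2\pi Tt^{-1}\alpha$ has bounded geometry. Its pointed limits are one $\TN$ for each $m_i\notin\{0,1/2\}$, one of the spaces of Lemma \ref{l:ah} at each end, and flat $\RR^3\times S^1$ elsewhere. The double cover occurs exactly at an end with equal terminal areas.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The approximate metric.} On $\RR/\ZZ$, place charges $1$ at the points $\pm m_i$, and charges $-4$ at $0$ and $1/2$. Call the charges $n_l$ and their positions $\mu_l$. The total charge is $2\nu$. With $V_0=T-2\nu\log|u|$ and the Bessel function $\mathsf K_0$, put
\[
L=\tfrac12V_0\mu^2-\frac{2\pi a}t\psi-\sum_ln_l\sum_{k\ge1}\frac{\mathsf K_0(2\pi k|u|)}{2\pi^2k^2}\cos2\pi k(\mu-\mu_l).
\]
This function is harmonic for $u\ne0$, and $V=L_{\mu\mu}$ is the periodic potential of the charges. Near $u=0$ we have $L=\mathsf p(\mu)\log|u|+O(T)$. The function $\mathsf p$ is even, continuous and piecewise linear, with slope $2-i$ on $(m_i,m_{i+1})$, where $m_0=0$. The translation $\mu\mapsto\mu+1$ adds $V_0$ to $\log|\xi|$. So the quotient by this translation and the involution agrees with $S$ over $\{|u|\ge1\}$.

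Let $k=2$ if $m_1>0$, and $k=1$ if $m_1=0$. Near the origin, the function
\[
L-\mathsf p(0)\log|u|-T_0^{-1}L_k(T_0u,T_0\mu)
\]
is smooth, harmonic, even in $\mu$ and radial in $u$. For a suitable $T_0=T+O(1)$ it is a constant plus $O(r^4)$. We now multiply the metric by $T_0$, and put $\hat r=T_0r$. Cut off the $O(r^4)$ term on $2\sqrt T\le\hat r\le3\sqrt T$. Then attach the core of Lemma \ref{l:ah}, cutting off $v$ on $\sqrt T\le\hat r\le2\sqrt T$. Do the same at $\mu=1/2$.

Map the result to $S$ by \eqref{e:iota}, with $\eta$ also cut off in $\mu$ on a short interval just above $m_2$. On the cores use $Y_k\subset Y$, and between the two ends use the toric charts of the $\I_{2\nu}$ surface. Outside the cores, $\log|\xi|\ge c\hat r\ge c\sqrt T$ on the support of $d\eta$. So the map is a local diffeomorphism. It is proper, and bijective over the region $|u|\ge C$. Hence it is a diffeomorphism.

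Transport the potential $K+\mathsf p(0)\log|u|$ near the first end, and the corresponding potential near the second. We obtain a K\"ahler form $\tilde\alpha$ on $S$. Its relative volume error is $O(T^{-3/2})$ on the two gluing annuli. It is $O(e^{-c\sqrt T})$ on the rest of $\{|u|\le1\}$, and zero elsewhere.

\emph{Its class.} Divide areas by $2\pi T_0$. The double components then have areas $m_{i+1}-m_i$. The transported potential is smooth at the general point of $C_+$. Along $C_-$ and $C_0$ it has the singularities $-m_1\log|\zeta'|$ and $-(m_1+m_2)\log|\zeta'|$. So near $C_\pm$ the class is $m_1C_-+(m_1+m_2)C_0$, and $C_\pm$ has area $m_2\pm m_1$, as required.

By construction, $\frac t{2\pi T_0}\tilde\alpha=t\osf+dd^c\tilde\psi$. Here $\tilde\psi=a\psi+O(t)$ for $|u|\ge1$, and $\tilde\psi$ has logarithmic poles with coefficients $O(t)$. Thus $dd^c(\varphi-\tilde\psi)$ is a smooth form plus a vertical divisor of degree zero on every component. By Zariski's lemma, this divisor is an $O(t)$ multiple of the fiber. Adding an $O(t)$ multiple of $\log|z|$ to $\tilde\psi$ makes $\varphi-\tilde\psi$ smooth.

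\emph{The barrier.} Let $\chi_1(|u|)$ solve $\Delta_u\chi_1=T-\nu\log(1+|u|^2)$ with $\chi_1(0)=0$. Outside balls of fixed size about the cores and the unit charges, $T_0\chi_1$ has bounded $dd^c$, and its Laplacian is at least $c$. Cut it off inside the cores. On each ALF limit, solve $\Delta h=g$, where $g\ge0$ is compactly supported and large on the ball. Then $h=O(1/\hat r)$. Add $h$, cut off at a large fixed radius. A multiple of the result is a barrier $\chi$ for $\tilde\alpha$, and it is constant on $\p S$.

\emph{The exact metric.} Consider the Dirichlet problem for $\tilde\alpha+dd^cv$, with the required volume form and $v|_{\p S}=0$. The function $CT^{-3/2}(\chi-\chi|_{\p S})$ is a smooth subsolution. By \cite[Theorem 1.1]{GL}, this implies the existence of a smooth solution.

To estimate $v$, apply Lemma \ref{l:stamp} on $\{|u|\le R\}$, where $R\ge2$. Let $\fm$ be the volume form times the error bound above, so that $\fm(S)\le C$. We claim that we may take
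\begin{equation}\label{e:sob}
A=C\big(T^{-1/2}+T^{-1}\log R\big).
\end{equation}
On a gluing annulus, the Sobolev inequality controls the deviation from the mean with constant $CT^{-1/2}$. The Dirichlet energy dominates the Euclidean energy of the circle average on $\CC\times\RR/T_0\ZZ$ outside the cores. Integrating radially, the square of the mean is at most the energy times
\[
C\int_{\sqrt T}^\infty\frac{d\hat r}{\hat r^2}+C\int_T^{RT}\frac{d\hat r}{T\hat r}.
\]
Finally, $\{|u|\le2\}$ has bounded geometry and volume $O(T^3)$. Its Sobolev constant is therefore polynomial in $T$, and the exponentially small part of $\fm$ is harmless. This proves \eqref{e:sob}.

On all of $S$ we have $\log R=O(T)$, so $|v|\le C$. At $|u|=T$ the curvature scale is at least $cT^2$, and the fibers have diameter $O(T)$. By Theorem \ref{t:savin}, $v$ oscillates by $O(1/T)$ on these fibers. Subtract the harmonic function of $z$ whose boundary values are the fiber averages, and apply \eqref{e:sob} with $R=T$. On $\{|u|\le T\}$ we find that $v$ is pluriharmonic up to $O(T^{-1/2})$.

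Theorem \ref{t:savin} now shows that $dd^cv\to0$ in every $C^k$ on $\{\rho\le t^{1/5}\}$. For $|u|\ge T/2$ this uses only $|v|\le C$. So $\alpha=\frac t{2\pi T_0}(\tilde\alpha+dd^cv)$ has all the stated properties.
\end{proof}

\subsection{Comparison with the model}

\begin{proposition}\label{p:star}
Either $x_j$ is regular, or $2\pi Tt^{-1}\omega_t$ converges at $x_j$ to the product of $\CC^m$ with a non-flat limit from Proposition \ref{p:model}. Each of these limits occurs.
\end{proposition}

\begin{proof}
Put $\eta=10^{-3}$, $r_1=t^{1/4}$ and $r_2=t^{1/2-\eta}$. Proposition \ref{p:iter} gives a model $H+a\psi+h$ with error $Ct^{1/120}r_1^2$ on $P^\circ_{r_1}$. Construct $\alpha$ with this value of $a$, and put $v=\varphi-H-\psi_\alpha-h$.

Lemma \ref{l:slice} extends the bound to $\{|u|\ge1\}$. On the part $\{|u|\le2\}$ of each slice, \eqref{e:slicevol} and Lemma \ref{l:stamp} extend it with a further error $t\Lambda^C$. Thus $|v|\le Ct^{1/120}r_1^2$ on all of $P_{r_1}$.

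For $r_2\le r\le r_1$, the rescalings of $\alpha+dd^cH$ satisfy (a) and (b) of Section \ref{s:prelim}. The volume error is $O(r)=o(t^{1/120})$. Apply Lemma \ref{l:lin} and \eqref{e:expand}, subtracting only pluriharmonic polynomials. For a fixed small $\theta$, a bound $\e r^2$ on $P_r$ with $t^{1/120}\le\e=o(1)$ improves to $\theta^{2-\eta}\e r^2$ on $P_{\theta r}$. By induction, modulo pluriharmonic functions,
\[
|v|\le Ct^{1/120}(r_1/r)^\eta r^2\quad\text{on }P_r,\qquad r_2\le r\le r_1 .
\]
If $\rho(x_j)\ge r_2/4$, this estimate or Proposition \ref{p:iter} shows that $x_j$ is regular. On $P_{r_2}$ we have $|v|\le t^{1+1/200}=o(t/T)$. By Theorem \ref{t:savin}, the metrics $2\pi Tt^{-1}\omega_t$ and $2\pi Tt^{-1}(\alpha+dd^cH)$ differ by $o(1)$ in every $C^k$ on $P_{r_2/2}$. So they have the same pointed limits. A sequence with limit $\RR^3\times S^1\times\CC^m$ is regular.
\end{proof}

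\section{Proof of the main results and further remarks}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (1) is Proposition \ref{p:ss}, since $T=\nu\Lambda/2$ on $f^{-1}(p)$. Part (2) follows from Propositions \ref{p:iter} and \ref{p:liou}. The limit does not depend on the sequence, because $H_0$, $\cG$ and $\alpha$ can be fixed in advance. Part (3) follows from Propositions \ref{p:model} and \ref{p:star}.

For part (4), Section \ref{s:finite} shows that there are no other bubbles. The function $a_4(0,\cdot)$ is open, so for any $c$ we can choose $w_j\to0$ with $a_4(0,w_j)=ct_j^{2/5}$. This gives the ALG bubbles. To obtain $\TN$, choose $w_j\to0$ with $t_j^{-2/5}|a_4(0,w_j)|\to\infty$, and let $x_j$ be a node in the slice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curv}]
In the notation \eqref{e:tn}, the Taub--NUT space has $|\Rm|^2=6(\rho+\frac12)^{-6}$. The maximum of $|\Rm|$ is $8\sqrt6$, attained at the origin. The nodes of a fiber with $\nu$ nodes give the lower bound.

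For the upper bound, let $x_j$ maximize $|\Rm_{g_{t_j}}|$. The curvature at $x_j$ is $o(\Lambda/t)$ if $f(x_j)$ stays away from $D$, if $x_j$ is regular, or if $x_j$ has an ALG bubble. Otherwise $2\pi Tt^{-1}g_t$ converges to $\TN\times\CC^m$ with $T\le\nu\Lambda/2$. The curvature is then at most $(8\sqrt6+o(1))\pi\nu\Lambda/t$.
\end{proof}

\begin{remark}
Some hypothesis on $p$ is necessary. Let $S\to\PP^1$ be an elliptic K3 surface with a fiber of finite monodromy, and let $S'\to A/\pm1$ be a Kummer surface. Then $S\times S'\to\PP^1\times(A/\pm1)$ is an elliptic Calabi--Yau fourfold. Take product classes. By Theorem \ref{t:main} and the Kummer construction \cite{Don}, one bubble is the product of an ALG space and an Eguchi--Hanson space. It has no flat factor.

We have not determined the bubbles at the remaining points of codimension at least two. Examples are the singular points of $B$, and the points where an $\I_\nu^*$ divisor meets another branch of $D$. In particular, we do not know whether every bubble splits off $\CC^{n-2}$ when $B$ is smooth and all fibers are curves.
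\end{remark}

\end{document}
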